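\documentclass[a4paper, oneside, 10pt, reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\title{Entropy and isomorphism theorems beyond unimodular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{introtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
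\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dfc}{def}

\begin{document}

\begin{abstract}
The entropy theory of amenable locally compact groups, from Ornstein and Weiss to Hauser and Schneider, requires the acting group to be unimodular. We develop a theory for the non-unimodular case and determine what becomes of the structure theorems of Sinai, Ornstein and Austin. Let $G$ be an amenable non-unimodular group that has a free ergodic action of zero entropy, as all closed subgroups of $\mathrm{GL}_n(\R)$ of this kind do. We show that a free ergodic action of $G$ either has zero entropy or factors onto the Poisson action, and that all free factors of the Poisson action are isomorphic to it. Both results have versions for arbitrary amenable non-unimodular groups. In contrast, the weak Pinsker theorem fails: $G$ has a free ergodic action of positive entropy from which no non-trivial factor of the Poisson action splits off. As an application, all non-trivial scale-invariant noises over $\R^d$ are isomorphic as actions of the similarity group. In the plane these include white noise and the scaling limit of critical percolation.
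\end{abstract}

\maketitle

\section{Introduction}

Much of the importance of entropy in ergodic theory rests on three structure theorems. By Sinai's theorem \cite{Sin64}, every ergodic transformation of positive entropy has a Bernoulli factor. By Ornstein's theorems \cite{Orn74}, the factors of Bernoulli shifts are classified by their entropy. By Austin's weak Pinsker theorem \cite{Aus18}, a Bernoulli shift carrying almost all of the entropy can be split off as a direct factor.

Ornstein and Weiss \cite{OW87} extended the first two theorems to amenable unimodular locally compact groups, subject to a condition on the group called zero self-entropy. Avni \cite{Avn10} developed their theory further by means of cross sections. More recently, Hauser and Schneider \cite{HS22} set out to build an entropy theory for general amenable topological groups, and obtained an intrinsic definition, based on Delone sets, for all amenable unimodular locally compact groups. Beyond amenability there are Seward's factor theorem for countable groups \cite{Sew20} and the entropy theory of locally compact sofic groups \cite{Bow23,Liu26}. These groups, too, are unimodular.

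Many basic amenable groups are not unimodular: the $ax+b$ group, the group of similarities of $\R^d$, and the minimal parabolic subgroups of non-compact simple Lie groups. For them, both approaches studied in \cite{HS22} break down. Let a locally compact group $G$ act on a probability space $(X,\mu)$, let $\alpha$ be a finite partition, and let $\alpha_F\defeq\bigvee_{g\in F}g^{-1}\alpha$. If $G$ is not discrete, then the infimum of $H_\mu(\alpha_F)/|F|$ over all finite sets, which is also its limit along thin F\o lner nets, is always $0$ \cite{HS22}. Averaging along van Hove nets compares the right-invariant function $F\mapsto H_\mu(\alpha_F)$ with a right Haar measure $\theta$. But in a non-unimodular group left translations rescale $\theta$, so that no set is almost invariant. The one isomorphism theorem for such groups that we are aware of is due to Wilkens \cite{Wil}, who showed by an explicit construction that Poisson processes of different intensities are isomorphic.

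The purpose of this article is to decide which of the three theorems hold without unimodularity. Throughout, $G$ is a non-compact, amenable, locally compact, second countable group, and actions preserve a probability measure on a standard Borel space. The role of the Bernoulli shift is played by the \emph{Poisson action} $\Pi$, the action of $G$ on the Poisson point process on $G\times\R$ whose intensity is the product of $\theta$ and Lebesgue measure.

Let us say that an action $X$ has \emph{positive entropy} if there are a finite partition $\alpha$, a constant $c>0$ and a random non-empty uniformly discrete set $\omega\subseteq G$ with right-invariant law such that, almost surely,
\[
H_\mu(\alpha_F)\,\geq\,c|F|\qquad\text{for all finite }F\subseteq\omega .
\]
Otherwise $X$ has \emph{zero entropy}. We call $G$ \emph{admissible} if it has a free ergodic action of zero entropy. This condition takes the place of zero self-entropy. It holds for all amenable non-unimodular closed subgroups of $\mathrm{GL}_n(\R)$ (Proposition~\ref{pro:linear}).

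\begin{introtheorem}[Factor theorem; Theorem \ref{the:factor} and Proposition \ref{pro:zero}]
Let $G$ be non-unimodular and admissible. A free ergodic action of $G$ either has zero entropy and is disjoint from $\Pi$, or has positive entropy and factors onto $\Pi$.
\end{introtheorem}

\begin{introtheorem}[Isomorphism theorem; Theorem \ref{the:iso}]
Let $G$ be non-unimodular. Every factor of $\Pi$ that itself factors onto $\Pi$ is isomorphic to $\Pi$. If $G$ is admissible, then every free factor of $\Pi$ is isomorphic to $\Pi$.
\end{introtheorem}

For the $ax+b$ group, freeness is automatic: up to isomorphism, its Poisson action has no factors other than itself and a point. Admissibility cannot be dropped from the statements in which it appears, as the stabilizer of an end of a tree shows (Example~\ref{exa:tree}). Without it, we prove that an ergodic action factors onto $\Pi$ exactly when it has positive entropy relative to some free factor.

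The isomorphism theorem also applies to actions that are not given as factors of $\Pi$. A \emph{scale-invariant noise} is a random field over $\R^d$ that is invariant under translations and dilations and whose restrictions to separated regions are independent (Definition~\ref{def:noise}).

\begin{introtheorem}[Theorem \ref{the:noise}]
Let $G$ be a closed group of similarities of $\R^d$ that contains all translations and dilations. Then every non-trivial $G$-invariant noise is isomorphic to $\Pi$ as an action of $G$.
\end{introtheorem}

In particular, there is an isomorphism between the scaling limit of critical planar percolation and Gaussian white noise that commutes with all translations, rotations and dilations. No isomorphism between them preserves the local $\sigma$-algebras, since percolation is a black noise in the sense of Tsirelson \cite{SS11,Tsi04}.

The third structure theorem behaves differently. It is known to fail for some non-amenable groups \cite{Bow22}. We show that amenability does not suffice.

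\begin{introtheorem}[Failure of the weak Pinsker property; Theorems \ref{the:split} and \ref{the:nosplit}]
If $G$ is unimodular, then every ergodic action $X$ that factors onto $\Pi$ is isomorphic to $X\times\Pi$. If $G$ is non-unimodular and admissible, then some ergodic action factors onto $\Pi$ but has no non-trivial factor of $\Pi$ as a direct factor.
\end{introtheorem}

Thus, among the non-compact amenable closed subgroups of $\mathrm{GL}_n(\R)$, this splitting property characterizes unimodularity. The first half of the theorem is a short deduction from Austin's work. It remains open whether the second half holds without admissibility.

Let us describe the proofs. Following Rudolph and Weiss \cite{RW00}, Danilenko and Park \cite{DP02} and Avni \cite{Avn10}, we study processes indexed by the classes of a hyperfinite equivalence relation on a cross section. In those works, and in \cite{DR09}, the relation preserves a measure. Here it is of type III, so that the points of a class carry different weights. For finite sets $F$ we replace $H(\alpha_F)/|F|$ by the Choquet integral
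\[
\int_0^1 H\bigl(\alpha_{\{t\in F\,\mid\,p(t)>\tau\}}\bigr)\,d\tau ,
\]
where $p$ is the normalized weight. The resulting quantity obeys an infimum rule in the spirit of Ollagnier \cite{Oll85}. It is not an invariant of the factor generated by $\alpha$. However, it has the continuity properties needed for the category method of Burton and Rothstein (see \cite{BKS00}), which we carry out in Sections \ref{sec:factor} and~\ref{sec:iso}. The counterexample in Section~\ref{sec:pinsker} exploits that one point can have the same weight as very many others together. This leaves room to protect every symbol of a process by an error-correcting code.

\section{Preliminaries}

\subsection{General notation}
We fix a right Haar measure $\theta$ on $G$ and define $\Delta\colon G\to\R_{>0}$ by $\theta(gA)=\Delta(g)\theta(A)$. The invariant measure of an action is denoted by $\mu$. An action is \emph{free} if almost all stabilizers are trivial. After an invariant null set has been discarded, factor maps and disintegrations may be assumed to be equivariant everywhere \cite[Appendix B]{Zim84}. We do this without further mention.

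A \emph{partition} is a Borel map into a finite set, and $\alpha\vee\beta\defeq(\alpha,\beta)$. We write $H$ for Shannon entropy and $\|\cdot\|$ for total variation distance. By Pinsker's inequality, this distance is at most the square root of the Kullback--Leibler divergence.

\subsection{The Poisson action}
Let $\M$ be the space of locally finite counting measures on $G\times\R$. Its vague topology is Polish and is induced by a metric of the form
\[
d(\eta,\eta')\,=\,\sum\nolimits_{i\geq1}2^{-i}\min\{1,|\eta(f_i)-\eta'(f_i)|\},\qquad f_i\in C_c(G\times\R).
\]
Let $g.\eta$ be the image of $\eta$ under $(h,r)\mapsto(hg^{-1},r)$. The action $\Pi$ is $\M$ equipped with the law of the Poisson process. It is free and mixing. Cutting $\R$ into countably many sets of infinite measure shows that $\Pi\cong\Pi\times\Pi\cong\Pi^{\N}$.

\subsection{Cross sections}\label{sub:cross}
Let $Y$ be a free action. For a Borel set $S\subseteq Y$ and $y\in Y$, put $\omega_y\defeq\{g\in G\mid gy\in S\}$. We call $S$ a \emph{cross section} if $GS$ is conull and there is an identity neighbourhood $U$ such that $(Ug)_{g\in\omega_y}$ is a disjoint family for every $y$. It is \emph{cocompact} if moreover $K\omega_y=G$ almost surely for some compact $K$, so that the $\omega_y$ are Delone sets. Every free action has a cocompact cross section \cite[Section 4]{KPV15}.

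By uniqueness of Haar measure, there are $\iota>0$ and a probability measure $\nu$ on $S$ with
\begin{equation}\label{eq:campbell}
\int_Y\sum_{g\in\omega_y}f(g,gy)\,d\mu(y)\,=\,\iota\int_S\int_G f(g,s)\,d\theta(g)\,d\nu(s)\qquad(f\geq0).
\end{equation}
Let $R$ be the orbit relation restricted to $S$, and let $[s]$ be the class of $s$. For $t=gs\in[s]$, the \emph{weight} of $t$ relative to $s$ is $w(t,s)\defeq\Delta(g)^{-1}$. Choose $u\geq0$ with $\int u\,d\theta=1$ and apply \eqref{eq:campbell} to $\sum_{g,g'\in\omega_y}u(g)f(gy,g'y)$, once in each variable. This gives
\begin{equation}\label{eq:transport}
\int_S\sum_{t\in[s]}f(s,t)\,d\nu(s)\,=\,\int_S\sum_{t\in[s]}f(t,s)\,w(t,s)\,d\nu(s)\qquad(f\geq 0).
\end{equation}

Since $G$ is amenable, $R$ is hyperfinite modulo a null set \cite{CFW81}; see also \cite[Proposition 2.6]{KKR18}. We fix Borel equivalence relations $R_1\subseteq R_2\subseteq\cdots$ with union $R$ such that each class $R_n[s]$ has at most $n$ elements. We also fix a Borel linear order $<$ on $S$, and order each class by decreasing weight:
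\[
t\prec s\quad:\Longleftrightarrow\quad w(t,s)>1,\ \text{ or }\ w(t,s)=1\text{ and }t<s .
\]
The word \emph{first} always refers to $\prec$.

The next lemma contains the consequences of non-unimodularity on which our constructions rest.

\begin{lemma}\label{lem:typeIII}
Let $G$ be non-unimodular and let $Y$ be free and ergodic. Modulo null sets, the following hold.
\begin{itemize}
\item[(i)] For every non-null $D\subseteq S$ there are injective Borel maps $\phi_1,\phi_2,\ldots\colon S\to D$ with disjoint images and with $\phi_i(s)\in[s]$.
\item[(ii)] For every $\delta>0$ there is a Borel map $T\colon S\to S$ with $Tt\in[t]$ such that
\[
w(t,Tt)\leq\delta\qquad\text{and}\qquad\sum\nolimits_{t\in T^{-1}(s)}w(t,s)=1\qquad(s,t\in S).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $f\nu$ is $R$-invariant for some $f\colon S\to(0,\infty)$. Then $f(gs)=\Delta(g)f(s)$ whenever $s,gs\in S$, and this formula extends $f$ to $Y$. This is impossible, since $f$ and $f\circ g$ have the same distribution on $Y$. So $R$ is ergodic and of type III. For such a relation, any two non-null sets are related by a Borel bijection with graph in $R$ \cite{HO81}. Apply this to $S$ and countably many disjoint non-null subsets of $D$.

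(ii) For a partially defined map $T$ with $w(t,Tt)\leq\delta$, let $m(s)\defeq\sum_{t\in T^{-1}(s)}w(t,s)$. By \eqref{eq:transport}, $\int m\,d\nu$ is the measure of the domain of $T$. By exhaustion, choose $T$ maximal modulo null sets subject to $m\leq1$. Suppose that the complement $D$ of its domain is non-null. Then $m\leq1-\delta'$ on a non-null set $A$, for some $\delta'\in(0,\delta)$. The maps from (i) satisfy
\[
\sum\nolimits_i\int_A w(\phi_is,s)\,d\nu(s)\,=\,\sum\nolimits_i\nu(\phi_iA)\,\leq\,1 .
\]
Hence, for some $i$, we have $w(\phi_is,s)\leq\delta'$ on a non-null subset of $A$. Setting $T(\phi_is)\defeq s$ there contradicts maximality. So $T$ is defined almost everywhere, and $m=1$.
\end{proof}

\subsection{Extensions}\label{sub:ext}
Let $Z\to Y$ be an extension with disintegration $(\mu_y)_{y\in Y}$. The preimage $Z_S$ of $S$ is a cross section of $Z$, with measure $\PP_S\defeq\int\mu_s\,d\nu(s)$. A partition $\alpha$ of $Z_S$ defines random variables
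\[
\alpha_t(z)\defeq\alpha(gz)\qquad(t=gs\in[s])
\]
on $(Z,\mu_s)$. Their joint law depends only on the class $[s]$. For finite $F\subseteq[s]$ we put $\alpha_F\defeq(\alpha_t)_{t\in F}$. Laws and entropies of such variables are always taken with respect to $\mu_s$.

Conversely, a Borel family of probability spaces over $S$, with consistent measure preserving identifications along $R$, induces an extension of $Y$. These two constructions are inverse to each other and respect factor maps over $Y$. We can therefore define extensions by specifying processes on the classes.

Now let $S$ be cocompact. Choose precompact open identity neighbourhoods $U\subseteq V$ with $\theta$-null boundaries such that $(Ug)_{g\in\omega_y}$ is disjoint and $V\omega_y=G$. The \emph{cell} of $s\in S$ is
\[
C_s\,\defeq\,U\cup\Bigl(V\setminus\Bigl(U\omega_s\cup\bigcup\nolimits_{g\in\omega_s,\ gs<s}Vg\Bigr)\Bigr).
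\]
Cells have null boundaries, and $(C_{gy}g)_{g\in\omega_y}$ is a locally finite partition of $G$. The restrictions of a Poisson process to different cells are independent and have non-atomic laws. Hence \emph{$Y\times\Pi\to Y$ is the extension given by independent uniform labels in $[0,1]$ on each class}. If $S$ is not cocompact, then the latter extension is still a factor of $Y\times\Pi$, as one sees by using $U$ in place of $C_s$.

We need to discretize these labels. Let $(B_i)_{i\geq1}$ be a base of $G\times\R$ that is closed under finite intersections and consists of precompact sets with null boundary. Define
\[
q_k(s,\eta)\,\defeq\,\bigl(\min\{k,\eta(B_i\cap(C_s\times\R))\}\bigr)_{i\leq k}.
\]
Each $q_k(s,\cdot)$ is locally constant at $\Pi$-almost every $\eta$. These partitions increase with $k$, and together they determine $\eta$ on $C_s\times\R$. Consequently, for every $\epsilon>0$ there are $k\in\N$, a compact $L\subseteq G$ and a Borel map $\rho\colon Y\times\M\to\M$ such that
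\begin{equation}\label{eq:rho}
\begin{gathered}
\rho(y,\eta)\text{ is a function of $y$ and of the symbols }\bigl(q_k(gy,g.\eta)\bigr)_{g\in\omega_y\cap L},\\
\text{and }\ \EE\,d(\eta,\rho(y,\eta))<\epsilon\ \text{ on }Y\times\Pi .
\end{gathered}
\end{equation}
We regard $\rho$ as defined for all strings of symbols. Note that, by \eqref{eq:campbell}, any two partitions $\xi,\xi'$ of $Z_S$ satisfy
\begin{equation}\label{eq:errors}
\mu\{z\mid\xi(gz)\neq\xi'(gz)\text{ for some }g\in\omega_y\cap L\}\,\leq\,\iota\,\theta(L)\,\PP_S(\xi\neq\xi'),
\end{equation}
where $y$ denotes the image of $z$.

\subsection{Joinings with the Poisson action}
Let $X$ be an action. Consider the probability measures on $X\times\M$ with first marginal $\mu$. We write $\lambda_j\to\lambda$ if the integrals of $1_A(x)f(\eta)$ converge for all Borel $A\subseteq X$ and all bounded continuous $f$. This convergence is induced by a metric
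\[
\dist(\lambda,\lambda')\,=\,\sum\nolimits_{i\geq1}2^{-i}\Bigl|\int1_{A_i}(x)f_i(\eta)\,d(\lambda-\lambda')\Bigr|
\]
with $1$-Lipschitz functions $f_i\colon\M\to[0,1]$. In particular,
\[
\dist(\law(x,\eta),\law(x,\eta'))\leq\EE\,d(\eta,\eta')
\]
whenever $x,\eta,\eta'$ are defined on one probability space.

The set $\J(X)$ of joinings of $X$ and $\Pi$ is compact, and $\lambda\mapsto\lambda(A\times B)$ is continuous on it for all Borel sets $A,B$. We call $\lambda\in\J(X)$ a \emph{graph} if it is carried by the graph of a factor map $X\to\Pi$. This is the case if and only if
\[
\dfc(\lambda)\,\defeq\,\inf\nolimits_\psi\int d(\eta,\psi(x))\,d\lambda(x,\eta)
\]
vanishes, where $\psi$ ranges over all Borel maps $X\to\M$. It suffices to use maps with finitely many values, so $\dfc$ is upper semicontinuous. Baire's theorem thus gives the following.

\begin{lemma}\label{lem:baire}
Let $\J'\subseteq\J(X)$ be closed. If $\{\lambda\in\J'\mid\dfc(\lambda)<\epsilon\}$ is dense in $\J'$ for every $\epsilon>0$, then the graphs form a dense $G_\delta$ subset of $\J'$.
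\end{lemma}

The next lemma is our substitute for the Rokhlin lemma. The point processes that it produces need not be Poisson.

\begin{lemma}\label{lem:simulation}
Let $X$ be free, and let $\lambda$ be an invariant probability measure on $X\times\M$ with first marginal $\mu$. Then there are equivariant Borel maps $\eta_j\colon X\to\M$ with $\law(x,\eta_j(x))\to\lambda$.
\end{lemma}

\begin{proof}
Choose a cocompact cross section $S$ of $X$. For $x\in X$, let $g\in\omega_x$ be the element with $e\in C_{gx}g$, and let $r_n(x)$ be the first point of $R_n[gx]$. Write $x=u_n(x)r_n(x)$ with $u_n(x)\in G$. Given a Borel map $\psi\colon S\to\M$, define $\eta_\psi(x)\in\M$ by requiring that, for each $g\in\omega_x$,
\[
\eta_\psi(x)=g^{-1}.\psi(gx)\quad\text{on}\quad\{h\in G\mid r_n(hx)=gx\}\times\R .
\]
The map $\eta_\psi$ is equivariant. A compact set $L\ni e$ meets finitely many cells, so $r_n$ is constant on $Lx$ with probability tending to $1$. On this event $\eta_\psi(x)$ agrees with $u_n(x).\psi(r_nx)$ on $L\times\R$. Hence $\EE\,d(\eta_\psi(x),u_n(x).\psi(r_nx))\to0$, uniformly in $\psi$.

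It remains to approximate $\lambda$, for fixed $n$, by the law of $(x,u_n(x).\psi(r_nx))$. Let $\sigma$ be the law of $r_n$. It is non-atomic, because orbits of a free action of a non-compact group are null. For a test function $1_A(x)f(\eta)$, put
\[
\Phi(t,\eta)\defeq\EE\bigl[1_A(x)f(u_n(x).\eta)\bigm| r_n(x)=t\bigr].
\]
This function is bounded, and continuous in $\eta$. Let $(\lambda_x)$ be the equivariant disintegration of $\lambda$. The two integrals to be compared are then
\[
\iint\Phi(t,\eta)\,d\lambda_t(\eta)\,d\sigma(t)\qquad\text{and}\qquad\int\Phi(t,\psi(t))\,d\sigma(t).
\]
Over a non-atomic space, the Young measures given by functions are dense \cite[Chapter 2]{CRV04}. That is, a suitable $\psi$ makes these integrals arbitrarily close for any finitely many such $\Phi$.
\end{proof}

\section{Weighted entropy}\label{sec:entropy}

\subsection{A weighted infimum rule}
Let $Z\to Y$ be an extension of a free action with cross section $S$. For a finite non-empty set $F\subseteq[s]$, define
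\[
p_F(t)\,\defeq\,\frac{w(t,s)}{\sum_{t'\in F}w(t',s)}\quad(t\in F),\qquad F^\tau\,\defeq\,\{t\in F\mid p_F(t)>\tau\}.
\]
These do not depend on $s$. Whenever $n$ is fixed and $F$ occurs under an integral over $s$, it stands for $R_n[s]$. With this convention, \eqref{eq:transport} gives
\begin{equation}\label{eq:average}
\int_Sf\,d\nu\,=\,\int_S\sum\nolimits_{t\in F}p_F(t)f(t)\,d\nu(s)\,=\,\int_S\int_0^1\sum\nolimits_{t\in F^\tau}f(t)\,d\tau\,d\nu(s).
\end{equation}
For partitions $\alpha,\beta$ of $Z_S$, we define
\[
h_n(\alpha|\beta)\,\defeq\,\int_S\int_0^1H(\alpha_{F^\tau}|\beta_{F^\tau})\,d\tau\,d\nu(s),\qquad h(\alpha|\beta)\,\defeq\,\inf\nolimits_nh_n(\alpha|\beta),
\]
and we omit $\beta$ if it is trivial. Note that $h_1(\alpha|\beta)=\int H(\alpha_s|\beta_s)\,d\nu(s)$. If $G$ is unimodular, then $h_n(\alpha)$ is the usual average of $H(\alpha_F)/|F|$.

\begin{lemma}\label{lem:entropy}
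The following hold.
\begin{itemize}
\item[(i)] The sequence $h_n(\alpha|\beta)$ is non-increasing.
\item[(ii)] Both $h_n$ and $h$ increase with $\alpha$, decrease with $\beta$, and satisfy the chain rule
\[h(\alpha\vee\gamma|\beta)=h(\gamma|\beta)+h(\alpha|\gamma\vee\beta).\]
\item[(iii)] $h(\alpha)=\int_SH(\alpha_s\mid\alpha_t:t\prec s)\,d\nu(s)$.
\item[(iv)] We have $h(\alpha)>0$ if and only if there are $c>0$ and a non-null $D\subseteq S$ such that
\begin{equation}\label{eq:uniform}
H(\alpha_E)\geq c|E|\quad\text{for all finite sets $E\subseteq D$ contained in one class.}
\end{equation}
In this case $h(\alpha)\geq c\,\nu(D)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let an $R_{n+1}$-class $F$ be the union of the $R_n$-classes $F_i$. On $F_i$ we have $p_F=p_F(F_i)\,p_{F_i}$. Subadditivity and a change of variables give
\[
\int_0^1H(\alpha_{F^\tau}|\beta_{F^\tau})\,d\tau\leq\sum_i\int_0^1H(\alpha_{F^\tau\cap F_i}|\beta_{F^\tau\cap F_i})\,d\tau=\sum_ip_F(F_i)\int_0^1H(\alpha_{F_i^\tau}|\beta_{F_i^\tau})\,d\tau .
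\]
Now integrate and use \eqref{eq:average}.

(ii) This follows from (i) and the same properties of $H$.

(iii) Each $F^\tau$ is an initial segment of $(F,\prec)$. By the chain rule and \eqref{eq:average},
\[
h_n(\alpha)=\int_SH(\alpha_s\mid\alpha_t:t\in R_n[s],\ t\prec s)\,d\nu(s).
\]
Martingale convergence gives the claim.

(iv) If $h(\alpha)>0$, choose $c>0$ such that the integrand in (iii) is at least $c$ on a non-null set $D$. The chain rule along $\prec$ gives \eqref{eq:uniform}. Conversely, \eqref{eq:uniform} implies $H(\alpha_{F^\tau})\geq c|F^\tau\cap D|$, and so $h_n(\alpha)\geq c\,\nu(D)$ by \eqref{eq:average}.
\end{proof}

We will use three further properties. First,
\[
|h(\alpha)-h(\alpha')|\leq h_1(\alpha|\alpha')+h_1(\alpha'|\alpha),
\]
so $h$ is continuous in the partition. Second, for fixed alphabets, $h_n(\alpha|\beta)$ depends continuously on the laws of $(\alpha_F,\beta_F)$. Third, for an intermediate extension $Z\to W\to Y$, put $h(\alpha|W)\defeq\inf_\beta h(\alpha|\beta)$, where $\beta$ ranges over the partitions of $W_S$. Exchanging the infima over $\beta$ and $n$ shows that $h(\alpha|W)$ is the quantity $h(\alpha)$ computed for the extension $Z\to W$ and the cross section $W_S$.

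\subsection{Positive and zero entropy}

\begin{definition}
An extension $Z\to Y$ of a free action has \emph{positive entropy} if $h(\alpha)>0$ for some partition $\alpha$ of $Z_S$, and \emph{zero entropy} otherwise.
\end{definition}

This does not depend on the cross section. Indeed, let $\alpha$ and $D$ satisfy \eqref{eq:uniform}, and let $S'$ be another cross section. By the Lusin--Novikov theorem, a non-null part of $D$ can be mapped injectively into $S'$ along orbits. Its image is non-null, and transporting $\alpha$ preserves \eqref{eq:uniform}.

For any action $Y'$, the extension $Z\to Y$ has positive entropy if and only if $Z\times Y'\to Y\times Y'$ does. To see this, use the cross section $S\times Y'$. The partitions $\alpha\vee\gamma$, with $\alpha$ defined on $Z_S$ and $\gamma$ on $Y'$, generate the $\sigma$-algebra, and $h(\alpha\vee\gamma)$ is equal to the original $h(\alpha)$.

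It follows that, for an action $X$, positivity of the entropy of $X\times Y\to Y$ does not depend on the free action $Y$, and that it can be tested on partitions of $X$. By Lemma~\ref{lem:entropy}(iv), it is equivalent to $X$ having positive entropy as defined in the introduction. In one direction, take $\omega=\{g\mid gy\in D\}$. In the other, let $Y$ be the product of $\Pi$ and the law of $\omega$, and let $S=\{e\in\omega\}$. Clearly, factors of actions of zero entropy have zero entropy.

\begin{proposition}\label{pro:zero}
\begin{itemize}
\item[(i)] If $Y$ is free, and both $Y$ and $Z\to Y$ have zero entropy, then so does $Z$.
\item[(ii)] Every action of zero entropy is disjoint from $\Pi$.
\item[(iii)] For any action $W$, every factor of $W\times\Pi$ of zero entropy is $W$-measurable.
\end{itemize}
\end{proposition}

\begin{proof}
In each case we multiply by an independent free action $Y'$, and compute $h$ over a cocompact cross section $S$ of $Y'$.

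(i) The extension $Z\times Y'\to Y\times Y'$ has zero entropy, so $h(\alpha|Y\times Y')=0$ for every $\alpha$. For each partition $\beta$ of $Y\times S$, we have $h(\alpha)\leq h(\beta)+h(\alpha|\beta)=h(\alpha|\beta)$. Hence $h(\alpha)=0$.

(ii) Consider a joining of $\Pi$ with an action $X$ of zero entropy. Let $\xi\defeq q_k$ and let $\beta$ be a partition of $X$. The variables $\xi_t$ are independent, so $h_n(\xi)=h(\xi)$. Thus
\[
h_n(\xi|\beta)\geq h(\xi|\beta)\geq h(\xi)-h(\beta)=h_n(\xi).
\]
Since $F^\tau=F$ for small $\tau$, the variables $\xi_F$ and $\beta_F$ are independent for almost every $s$. Letting $k,n\to\infty$ shows that $\eta$ is independent of $\beta$.

(iii) Let $\gamma$ be a partition of $W\times\Pi$ with $H(\gamma|W)=2c>0$. Choose $\gamma'$ with $H(\gamma|\gamma')+H(\gamma'|\gamma)<c$ that depends only on $W$ and on the restriction of $\eta$ to $L\times\R$, for some compact $L$. Locally finite Borel graphs have countable Borel colourings. Hence there is a non-null $D\subseteq S$ such that, for each $y\in Y'$, the sets $Lg$ with $gy\in D$ are disjoint. The variables $\gamma'_t$, $t\in D\cap[s]$, are then independent given $W$. So, for finite $E\subseteq D\cap[s]$,
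\[
H(\gamma_E)\,\geq\,H(\gamma'_E|W)-|E|\,H(\gamma'|\gamma)\,=\,|E|\bigl(H(\gamma'|W)-H(\gamma'|\gamma)\bigr)\,\geq\,c|E| .
\]
Therefore $h(\gamma)>0$.
\end{proof}

\subsection{Admissible groups}

\begin{proposition}\label{pro:linear}
Every amenable non-unimodular closed subgroup $G$ of $\mathrm{GL}_n(\R)$ is admissible.
\end{proposition}

\begin{proof}
Embed $G$ as a closed subgroup of $\mathrm{SL}_{n+2}(\R)$ by $g\mapsto\operatorname{diag}(g,(\det g)^{-1},1)$. Let $\Gamma$ be a uniform lattice of the latter group \cite{Bor63}, and let $Y\defeq\mathrm{SL}_{n+2}(\R)/\Gamma$. The action of $G$ on $Y$ is ergodic by Moore's theorem \cite[Section 2.2]{Zim84}. For $\gamma\in\Gamma\setminus\{e\}$, the set of $h$ for which $h\gamma h^{-1}$ fixes the last basis vector is null. So the action is free.

Suppose that it has positive entropy. By continuity of $h$, this is witnessed by a partition $\alpha\colon Y\to A$ whose atoms have null boundary, together with some $c>0$ and a random set $\omega$. Fix a Riemannian metric on $Y$. Let $N_r$ be the set of points on whose $r$-ball $\alpha$ is not constant, and choose $r$ with $\mu(N_r)\log|A|\leq c/2$. Let $K$ be a compact identity neighbourhood of $G$ containing an element $g_0$ with $\Delta(g_0)>1$. Its elements act with a common Lipschitz constant $C>1$.

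Choose partitions $\gamma_m$ of $Y$ into $e^{O(m)}$ sets of diameter less than $rC^{-m}$. For $g\in K^m$, every atom of $\gamma_m$ on which $\alpha\circ g$ is not constant lies in $g^{-1}N_r$. Hence $H(\alpha\circ g\,|\,\gamma_m)\leq c/2$. For $E=\omega\cap K^m$ we get
\[
c|E|\,\leq\,H(\alpha_E)\,\leq\,H(\gamma_m)+c|E|/2 ,
\]
so $|E|$ has a deterministic bound $O(m)$. But its expectation is a fixed positive multiple of $\theta(K^m)\geq\Delta(g_0)^{m-1}\theta(K)$, a contradiction.
\end{proof}

\section{The factor theorem}\label{sec:factor}

\subsection{On processes of almost full entropy}
A process whose entropy is almost that of an independent process can be made independent by changing few symbols. The proof is the sequential coupling familiar from \cite{Orn74,Mar86}, carried out along $\prec$.

\begin{lemma}\label{lem:correction}
Let $Z\to Y$ be an extension of a free action, let $\xi\colon Z_S\to A$ be a partition, and let $(\kappa_s)_{s\in S}$ be a Borel family of probability vectors on $A$. There are an extension $Z'\to Z$ and a partition $\xi'$ of $Z'_S$ such that the variables $\xi'_t$, $t\in[s]$, are independent with laws $\kappa_t$, and
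\[
\PP_S(\xi\neq\xi')\,\leq\,\sqrt{h_1(\xi)-h(\xi)}+\int_S\|\law(\xi_s)-\kappa_s\|\,d\nu(s).
\]
If $S$ is cocompact and $\kappa_s$ is the law of $q_k(s,\cdot)$ on $\Pi$, we can arrange that $\xi'=q_k(s,\eta')$ for a factor map $\eta'\colon Z'\to\Pi$ that is independent of $Y$.
\end{lemma}

\begin{proof}
Extend $Z$ by independent uniform labels $(u_t)_{t\in[s]}$. Let $\pi_s$ be the conditional law of $\xi_s$ given $(\xi_t)_{t\prec s}$. Define $\xi'_s$ as a Borel function of $(\pi_s,\kappa_s,\xi_s,u_s)$ that realizes an optimal coupling of $\pi_s$ and $\kappa_s$. Given $(\xi_t,u_t)_{t\prec s}$, the variable $\xi'_s$ has law $\kappa_s$, while all $\xi'_t$ with $t\prec s$ are determined. This proves independence. Moreover, $\PP_S(\xi\neq\xi')$ is the mean of $\|\pi_s-\kappa_s\|$. The estimate thus follows from Lemma~\ref{lem:entropy}(iii) and Pinsker's inequality.

In the situation of the last statement, the factor generated by $Y$ and $\xi'$ is also a factor of $Y\times\Pi$. Take the relatively independent joining over it.
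\end{proof}

\subsection{On extracting random bits}
In the non-unimodular case, any positive amount of entropy yields arbitrarily many almost fair bits per point. The bits are obtained by a variant of von Neumann's procedure for simulating a fair coin.

\begin{lemma}\label{lem:bits}
Let $G$ be non-unimodular, let $Z$ be ergodic, and let $Z\to Y$ be an extension of positive entropy of a free action. For every partition $\beta$ of $Z_S$, every $l\in\N$ and every $\epsilon>0$, there is $\zeta\colon Z_S\to\{0,1\}^l$ with $h(\zeta|\beta)\geq l\log2-\epsilon$.
\end{lemma}

\begin{proof}
First, $h$ is unbounded. Indeed, take $\alpha$, $D$ and $c$ as in \eqref{eq:uniform}, and maps $\phi_i\colon S\to D$ as in Lemma~\ref{lem:typeIII}(i). The partition $\gamma_s\defeq(\alpha_{\phi_i(s)})_{i\leq N}$ satisfies $H(\gamma_E)\geq cN|E|$ for all $E$. Hence $h(\gamma)\geq cN$.

Let $\delta\in(0,1/2)$. If any two positive entries of a probability vector differ by a factor greater than $1+\delta$, then its entropy is at most $\sum_{j\geq0}(1+\delta)^{-j/2}$, since $-p\log p\leq\sqrt p$. Choose $\gamma$ with $h(\gamma)$ larger than this sum, and let $\pi_s$ be the conditional law of $\gamma_s$ given $(\gamma_t)_{t\prec s}$. By Lemma~\ref{lem:entropy}(iii), with positive probability there are symbols $a_0\neq a_1$ with
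\[
0<\pi_s(a_0)\leq\pi_s(a_1)\leq(1+\delta)\,\pi_s(a_0).
\]
Whenever such a pair exists, select one as a Borel function of $\pi_s$. Say that $s$ is \emph{marked with the bit $i$} if the pair exists and $\gamma_s=a_i$.

Marking has positive probability and $Z$ is ergodic. So almost surely the class $[s]$ contains a marked point. Hence, for large $n$, the set $D'$ of first points $s$ of $R_n$-classes with
\[
\mu_s(R_n[s]\text{ contains no marked point})<\delta
\]
is non-null. For $s\in D'$, let $\chi_s$ be the bit of the first marked point of $R_n[s]$, and let $\chi_s\defeq0$ if there is none. Define $\chi^*_s$ in the same way, but using an auxiliary independent fair coin if there is none.

Fix a finite $E\subseteq D'\cap[s]$ and a word $v\in\{0,1\}^E$. For $t\in E$ and $u\in R_n[t]$, put
\[
f_u\,\defeq\,\begin{cases}\frac{2}{1+\delta}\cdot1\{\text{the bit of $u$ is }v_t\}&\text{if $u$ is the first marked point of }R_n[t],\\1&\text{otherwise.}\end{cases}
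\]
Then $f_u$ is determined by $(\gamma_{u'})_{u'\preceq u}$, and its conditional expectation given $(\gamma_{u'})_{u'\prec u}$ is at most $1$. Thus $\EE\prod_uf_u\leq1$, and so
\[
\PP(\chi^*_E=v)\,\leq\,\Bigl(\frac{1+\delta}{2}\Bigr)^{|E|}\,\EE\prod\nolimits_uf_u\,\leq\,\Bigl(\frac{1+\delta}{2}\Bigr)^{|E|}.
\]
Since $\PP(\chi_t\neq\chi^*_t)<\delta$, we conclude that
\[
H(\chi_E)\,\geq\,H(\chi^*_E)-\sum\nolimits_{t\in E}H(\chi^*_t|\chi_t)\,\geq\,|E|(\log2-\delta'),
\]
where $\delta'\defeq\log(1+\delta)+H(\delta,1-\delta)$.

Finally, apply Lemma~\ref{lem:typeIII}(i) to $D'$. Collecting $lm$ of these bits at each point, we obtain $\zeta^1,\ldots,\zeta^m\colon Z_S\to\{0,1\}^l$ with $h(\bigvee_i\zeta^i)\geq lm(\log2-\delta')$. Now
\[
\sum\nolimits_ih(\zeta^i|\beta)\,\geq\,h\Bigl(\bigvee\nolimits_i\zeta^i\Bigr)-h(\beta),
\]
so some $i$ satisfies $h(\zeta^i|\beta)\geq l\log2-l\delta'-h(\beta)/m$. Take $\delta$ small and $m$ large.
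\end{proof}

\subsection{The relative factor theorem}
For an extension $Z\to Y$, let $\J_Y(Z)$ be the set of joinings in $\J(Z)$ under which $\eta$ is independent of $Y$. It is closed and contains the product joining.

\begin{proposition}\label{pro:relative}
Let $G$ be non-unimodular, let $Z$ be ergodic, and let $Z\to Y$ be an extension of positive entropy of a free action. Then the graphs are dense in $\J_Y(Z)$.
\end{proposition}

\begin{proof}
Let $S$ be a cocompact cross section of $Y$. Fix $\lambda\in\J_Y(Z)$ and $\epsilon>0$, and choose $k$, $L$ and $\rho$ as in \eqref{eq:rho}. On the extension $(Z\times\M,\lambda)\to Y$, consider the partition $\xi\defeq q_k$, with alphabet $A$. Its variables are independent, so $h_1(\xi)=h(\xi)$. We claim that there are partitions $\xi^j\colon Z_S\to A$ such that
\begin{gather}
\int_S\|\law(\beta_F,\xi^j_F)-\law(\beta_F,\xi_F)\|\,d\nu(s)\longrightarrow0\quad\text{for all $n$ and all partitions $\beta$ of $Z_S$,}\label{eq:copy1}\\
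\liminf\nolimits_jh(\xi^j)\,\geq\,h(\xi).\label{eq:copy2}
\end{gather}

Let $\delta>0$. Every sufficiently fine partition $\beta$ of $Z_S$, and then every sufficiently large $n$, satisfy
\[
h(\xi|\beta)\leq h(\xi|Z)+\delta\qquad\text{and}\qquad h_n(\beta|\xi)\leq h(\beta|\xi)+\delta .
\]
By a diagonal argument, it is enough to obtain \eqref{eq:copy1} for such $\beta$ and $n$, and \eqref{eq:copy2} up to an error of $2\delta$.

Let $\hat\beta_s$ be the word $\beta_{R_n[s]}$, listed in the order $\prec$. By Lemma~\ref{lem:bits}, there is $\zeta\colon Z_S\to\{0,1\}^j$ with $h(\zeta|\hat\beta)\geq j\log2-1/j$. Let $t_F$ be the first point of the $R_n$-class $F$. It belongs to every non-empty set $F^\tau$, in particular to $F^\tau$ for $\tau<1/n$. Since $h_n(\zeta|\hat\beta)\geq h(\zeta|\hat\beta)$, it follows that
\begin{equation}\label{eq:fair}
\int_S\bigl(j\log2-H(\zeta_{t_F}|\beta_F)\bigr)\,d\nu(s)\,\leq\,n/j .
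\end{equation}
For each class $F$ and each value $b$ of $\beta_F$, divide $\{0,1\}^j$ in a Borel way into sets $I_{b,a}$, $a\in A^F$, whose proportions are within $2^{-j}$ of $\PP(\xi_F=a\mid\beta_F=b)$. Define
\[
\xi^j_F=a\quad:\Longleftrightarrow\quad\zeta_{t_F}\in I_{\beta_F,a}.
\]
Then \eqref{eq:fair} and Pinsker's inequality give \eqref{eq:copy1} for our $\beta$ and $n$.

By construction, $\xi^j_{F^\tau}$ is determined by $(\zeta\vee\hat\beta)_{F^\tau}$. Hence
\[
h_n(\zeta|\xi^j\vee\hat\beta)\,=\,h_n(\zeta|\hat\beta)-h_n(\xi^j|\hat\beta)\,\leq\,j\log2-h_n(\xi^j|\hat\beta),
\]
and therefore
\[
h(\xi^j|\beta)\,\geq\,h(\xi^j|\hat\beta)\,\geq\,h(\zeta|\hat\beta)-h_n(\zeta|\xi^j\vee\hat\beta)\,\geq\,h_n(\xi^j|\hat\beta)-1/j .
\]
We have $h(\xi^j)=h(\beta)+h(\xi^j|\beta)-h(\beta|\xi^j)$. Moreover, $h_n(\xi^j|\hat\beta)$ and $h_n(\beta|\xi^j)$ depend only on the laws in \eqref{eq:copy1}. So we obtain
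\begin{align*}
\liminf\nolimits_jh(\xi^j)\,&\geq\,h(\beta)+h_n(\xi|\hat\beta)-h_n(\beta|\xi)\\
&\geq\,h(\beta)+h(\xi|Z)-h(\beta|\xi)-\delta\\
&\geq\,h(\beta)+h(\xi|\beta)-h(\beta|\xi)-2\delta\,=\,h(\xi)-2\delta .
\end{align*}
This proves the claim.

By \eqref{eq:copy1} and \eqref{eq:copy2}, $h_1(\xi^j)-h(\xi^j)\to0$. Lemma~\ref{lem:correction} thus provides $\lambda_j\in\J_Y(Z)$ under which $\PP_S(q_k\neq\xi^j)\to0$. Let $\rho_j(z)$ be the value of $\rho$ at $y$ and the symbols $(\xi^j(gz))_{g\in\omega_y\cap L}$. From \eqref{eq:rho} and \eqref{eq:errors} we get
\[
\limsup\nolimits_j\int d(\eta,\rho_j(z))\,d\lambda_j\,\leq\,\epsilon .
\]
In particular, $\limsup_j\dfc(\lambda_j)\leq\epsilon$. For almost every $y$, the finitely many points read by $\rho$ lie in one $R_n$-class once $n$ is large. Hence \eqref{eq:copy1} implies that the law of $(z,\rho_j(z))$ converges to the law of $(z,\rho(y,\eta))$ under $\lambda$. The latter is within $\epsilon$ of $\lambda$. So $\limsup_j\dist(\lambda_j,\lambda)\leq2\epsilon$, and Lemma~\ref{lem:baire} applies.
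\end{proof}

\subsection{A proof of the factor theorem}

\begin{theorem}[Factor theorem]\label{the:factor}
Let $G$ be non-unimodular. For an ergodic action $X$, the following are equivalent.
\begin{itemize}
\item[(i)] $X$ factors onto $\Pi$.
\item[(ii)] $X$ is an extension of positive entropy of some free action.
\item[(iii)] The graphs form a dense $G_\delta$ subset of $\J(X)$.
\end{itemize}
If $G$ is admissible, then they are also equivalent to the following.
\begin{itemize}
\item[(iv)] $X$ is free and has positive entropy.
\end{itemize}
\end{theorem}

\begin{proof}
Since $\Pi\cong\Pi\times\Pi$ is free and has positive entropy, (i) implies (ii) and (iv). Proposition~\ref{pro:relative} shows that (ii) implies (i), and (iii) clearly implies (i). For the two remaining implications, fix $\lambda\in\J(X)$ and $\epsilon>0$. Let $Y$ be an auxiliary free action, independent of everything else. Fix a cocompact cross section $S$ of $Y$, and choose $k$, $L$ and $\rho$ as in \eqref{eq:rho}.

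(i)$\Rightarrow$(iii). As $\Pi\cong\Pi^\N$, the action $X$ has independent factors $Y_1,Y_2,\ldots$ isomorphic to $\Pi$. Consider the partition $\xi\defeq q_k$ on the extension $Z\defeq(X\times\M,\lambda)\times Y$ of $Y$. By independence of the $Y_j$, the mutual informations of any $\xi_E$ with the individual $Y_j$ add up to at most $H(\xi_E)$. Therefore the numbers
\[
\delta_j\defeq h(\xi)-h(\xi|Y\times Y_j)\geq0
\]
satisfy $\sum_j\delta_j\leq h(\xi)$, and so $\delta_j\to0$.

Apply Lemma~\ref{lem:correction} to $Z\to Y\times Y_j$, using the cross section $S\times Y_j$ and the cells of $S$. Since $h_1(\xi)=h(\xi)$ over $Y$, each of the two error terms is at most $\sqrt{\delta_j}$. We obtain a Poisson process $\eta'$ that is independent of $Y\times Y_j$ and, by \eqref{eq:rho} and \eqref{eq:errors}, satisfies
\[
\EE\,d(\eta,\eta')\leq2\epsilon+2\iota\theta(L)\sqrt{\delta_j}.
\]
So $\lambda$ is within $3\epsilon$ of $\J_{Y_j}(X)$ for large $j$. The extension $X\to Y_j$ has positive entropy, because it factors through $Y_j\times Y_{j+1}$. By Proposition~\ref{pro:relative}, $\lambda$ is within $4\epsilon$ of a graph.

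(iv)$\Rightarrow$(iii). Let $Y_0$ be a free ergodic action of zero entropy, and let $Z$ be an ergodic joining of $X$ and $Y_0$. Then $Z$ has positive entropy, and hence so does $Z\to Y_0$ by Proposition~\ref{pro:zero}(i). Lift $\lambda$ to a joining of $Z$ and $\Pi$. By Proposition~\ref{pro:zero}(ii), the lift belongs to $\J_{Y_0}(Z)$, so it is a limit of graphs. We may therefore assume that $\lambda=\law(x,\eta)$ for a factor map $\eta\colon Z\to\Pi$. It remains to remove the dependence on $Y_0$.

Consider $\xi\defeq q_k(s,\eta)$ on the extension $Z\times Y\to Y$. For partitions $\beta$ of $X\times S$ and $\gamma$ of $Y_0$, we have
\[
h(\xi|\beta)\,\leq\,h(\gamma)+h_1(\xi|\beta\vee\gamma)\,=\,h_1(\xi|\beta\vee\gamma).
\]
The right-hand side can be made arbitrarily small, so $h(\xi|X\times Y)=0$.

By Lemma~\ref{lem:simulation}, there are equivariant maps $\eta_j\colon X\to\M$ with $\law(x,\eta_j)\to\lambda$. Put $\xi^j\defeq q_k(s,\eta_j)$. Since $q_k(s,\cdot)$ is almost everywhere locally constant, $\law(\beta_F,\xi^j_F)\to\law(\beta_F,\xi_F)$ for all $s$, $n$ and $\beta$ as above. From $h(\xi^j)\geq h(\beta)-h_n(\beta|\xi^j)$ we obtain, letting first $j$ and then $n$ tend to infinity,
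\[
\liminf\nolimits_jh(\xi^j)\,\geq\,h(\beta)-h(\beta|\xi)\,=\,h(\xi)-h(\xi|\beta).
\]
Hence $\liminf_jh(\xi^j)\geq h(\xi)=h_1(\xi)=\lim_jh_1(\xi^j)$.

Lemma~\ref{lem:correction} now gives Poisson processes $\eta'_j$, defined on extensions of $X\times Y$ and independent of $Y$, with $\PP_S(q_k(s,\eta'_j)\neq\xi^j)\to0$. We estimate
\[
\EE\,d(\eta_j,\eta'_j)\,\leq\,\EE\,d(\eta_j,\rho(y,\eta_j))+\PP\bigl(\rho(y,\eta_j)\neq\rho(y,\eta'_j)\bigr)+\EE\,d(\rho(y,\eta'_j),\eta'_j).
\]
The last term is less than $\epsilon$, and the middle term tends to $0$ by \eqref{eq:errors}. The first term converges to the expectation in \eqref{eq:rho}. Indeed, $\eta_j$ is independent of $y$ and converges in law to the Poisson process, and the integrand is almost everywhere continuous in $\eta$. So for large $j$ the joining $\law(x,\eta'_j)$ is within $3\epsilon$ of $\lambda$ and satisfies $\dfc<3\epsilon$. Lemma~\ref{lem:baire} completes the proof.
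\end{proof}

\section{The isomorphism theorem}\label{sec:iso}

\subsection{A characterization of the Poisson action}

\begin{definition}
An action $X$ is \emph{approximable} if, for every partition $\alpha$ of $X$ and every $\epsilon>0$, the set
\[
\mathcal O(\alpha,\epsilon)\,\defeq\,\{\lambda\in\J(X)\mid\lambda(\alpha(x)\neq\alpha'(\eta))<\epsilon\text{ for some partition $\alpha'$ of }\Pi\}
\]
is non-empty.
\end{definition}

Every factor of $\Pi$ is approximable. So the following contains the isomorphism theorem stated in the introduction.

\begin{theorem}[Isomorphism theorem]\label{the:iso}
Let $G$ be non-unimodular. An action is isomorphic to $\Pi$ if and only if it is approximable and factors onto $\Pi$. If $G$ is admissible, then an action is isomorphic to $\Pi$ if and only if it is approximable and free.
\end{theorem}

\begin{proof}
The conditions are clearly necessary. Let $X$ be approximable. Under any joining with the ergodic action $\Pi$, the invariant subsets of $X$ are independent of $\eta$. So they are trivial, and $X$ is ergodic. If $X$ is free, then it is non-trivial and hence not disjoint from $\Pi$. It then has positive entropy by Proposition~\ref{pro:zero}(ii). Under either set of hypotheses, Theorem~\ref{the:factor} thus shows that the graphs form a dense $G_\delta$ subset of $\J(X)$.

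The sets $\mathcal O(\alpha,\epsilon)$ are open. We show that they are dense. Let $\lambda\in\J(X)$, let $\beta$ be a partition refining $\alpha$, and let $0<\delta<\epsilon$. Choose $\kappa\in\mathcal O(\beta,\delta)$, witnessed by $\beta'$. The relatively independent joining of $\lambda$ and $\kappa$ over $X$ is the law of a triple $(x,\eta,\eta')$. By Theorem~\ref{the:factor}, applied to $\Pi$ itself, there are factor maps $\psi_j\colon\Pi\to\Pi$ with
\[
\law(\eta,\psi_j(\eta))\to\law(\eta,\eta').
\]
Given $\eta$, sample $x_j$ from the conditional measure of $\kappa$ over $\psi_j(\eta)$, and put $\lambda_j\defeq\law(x_j,\eta)$. Since $\beta(x_j)\neq\beta'(\psi_j(\eta))$ with probability less than $\delta$, we have $\lambda_j\in\mathcal O(\alpha,\epsilon)$. Replacing $\beta$ by $\beta'$ on both sides, we also see that
\[
\limsup\nolimits_j|\lambda_j(A\times B)-\lambda(A\times B)|\leq2\delta
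\]
for all $\beta$-measurable $A\subseteq X$ and all Borel $B\subseteq\M$. As $\beta$ and $\delta$ were arbitrary, density follows.

Let $(\alpha_i)$ be an increasing sequence of partitions that generates the $\sigma$-algebra of $X$. By Baire's theorem, some graph belongs to all the sets $\mathcal O(\alpha_i,1/i)$. Under this joining, each of $x$ and $\eta$ is a function of the other. So it is the graph of an isomorphism.
\end{proof}

\begin{example}\label{exa:tree}
Let $G$ be the group of automorphisms of the $3$-regular tree that fix a given end. It is amenable and non-unimodular. Every vertex has one parent and two children. Let $X$ be the space of labellings that give the two children of each vertex the labels $0$ and $1$, in a uniformly random order and independently for different vertices. Independent uniform variables on the vertices form a factor of $\Pi$, and comparing siblings shows that $X$ does too.

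The action $X$ is free. Indeed, suppose that $g$ fixes a labelling. If $g$ translates along a ray to the end, then the labels on this ray are eventually periodic, which has probability $0$. Otherwise $g$ fixes such a ray pointwise, and the labels force $g=e$.

However, $X$ does not factor onto $\Pi$. If it did, it would produce an equivariant colouring of the vertices by $64$ colours, independent and uniform. Let $\ell(v)\in\{0,1\}^\N$ list the labels on the ray from $v$ to the end. The stabilizer of $v$ is transitive on the labellings with given $\ell(v)$. So the colour of $v$ is $f(\ell(v))$ for a fixed function $f$. For large $n$, the first $n$ letters determine $f$ up to an error of probability $1/8$. Take two siblings and match their descendants in generation $n$ according to these letters. This matching comes from an isomorphism of rooted trees, and the expected proportion of mismatched colours is at most $1/4$.

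On the other hand, there are fewer than $2^{2^n}$ such isomorphisms. For independent colours, each of them matches at least half of the colours with probability at most $2^{2^n}64^{-2^{n-1}}=4^{-2^n}$. So, with probability tending to $1$, all of them mismatch more than half. This is a contradiction.

Thus $X$ is a free factor of $\Pi$, of positive entropy by Proposition~\ref{pro:zero}(iii), that does not factor onto $\Pi$. Admissibility is therefore needed in Theorems \ref{the:factor} and~\ref{the:iso}.
\end{example}

\subsection{Scale-invariant noises}
In this subsection, $G=\R^d\rtimes(\R_{>0}\times O)$ for a closed subgroup $O\leq\mathrm{O}(d)$. This group is amenable and non-unimodular, and it is admissible by Proposition~\ref{pro:linear}.

\begin{definition}\label{def:noise}
A \emph{$G$-invariant noise} is an action $X$ of $G$ together with $\sigma$-algebras $\mathcal F_B$, indexed by the bounded open sets $B\subseteq\R^d$, such that
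\begin{itemize}
\item[---] the $\mathcal F_B$ increase with $B$ and generate the $\sigma$-algebra of $X$,
\item[---] $g\mathcal F_B=\mathcal F_{gB}$ for all $g\in G$, and
\item[---] $\mathcal F_{B_1},\ldots,\mathcal F_{B_n}$ are independent whenever $B_1,\ldots,B_n$ have disjoint closures.
\end{itemize}
\end{definition}

Examples are white noise and the symmetric stable noises. For $d=2$, the scaling limit of critical site percolation on the triangular lattice is another example. Here $\mathcal F_B$ is generated by the crossing events of quadrilaterals in $B$; see \cite{SS11} and \cite[Section 2]{GPS13}.

\begin{theorem}\label{the:noise}
All non-trivial factors of $\Pi$ and all non-trivial $G$-invariant noises are isomorphic to $\Pi$.
\end{theorem}

In both cases the translations act in a mixing way. So the theorem follows from Theorem~\ref{the:iso} and the next two lemmas.

\begin{lemma}
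A non-trivial action of $G$ whose restriction to $\R^d$ is mixing is free.
\end{lemma}

\begin{proof}
For $p\in\mathbb Q^d$, let $\delta_p$ be the dilation with centre $p$ and ratio $1/2$. By Poincar\'e recurrence, almost every stabilizer $G_x$ is, for each $p$, a limit point of $(\delta_p^nG_x\delta_p^{-n})_n$ in the Chabauty topology. Hence, if $G_x$ contains an element with linear part $A$, then it contains $z\mapsto p+A(z-p)$ for all $p\in\mathbb Q^d$. If $A\neq I$, two of these maps differ by a non-zero translation. So almost every non-trivial stabilizer contains a non-zero translation. But $G_x\cap\R^d$ is constant along $\R^d$-orbits, hence almost surely constant. By mixing it is trivial.
\end{proof}

\begin{lemma}
Every $G$-invariant noise $X$ is approximable.
\end{lemma}

\begin{proof}
By density and invariance, it suffices to treat an $\mathcal F_B$-measurable partition $\alpha$, where $B=(0,1)^d$. Let $\epsilon>0$. For $g\in G$, let $Q_g\defeq g^{-1}\overline B$, and let $\ell(g)$ be the side length of this cube. Then $\Delta(g)^{-1}=\ell(g)^d$, so weights are proportional to volumes. In the coordinates $g^{-1}(z)=\ell oz+v$, we have $d\theta=\ell^{-d-1}\,d\ell\,dv\,do$.

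For parameters $M>K>1$, consider the precompact open set
\[
E\defeq\{g\in G\mid Q_g\subseteq B,\ \ell(g)>K/M\}.
\]
Choose a compact identity neighbourhood $V$ with $\mu(\alpha\circ v\neq\alpha)<\epsilon$ for all $v\in V^{-1}V$. Let $g_1,\ldots,g_N\in E$ be a maximal family for which the sets $Vg_i$ are disjoint. Then $E\subseteq\bigcup_iV^{-1}Vg_i$ and $N\leq\theta(VE)/\theta(V)$. The partition $\gamma\defeq\bigvee_i\alpha\circ g_i$ is therefore $\mathcal F_B$-measurable and satisfies
\[
H(\gamma)\leq C(M/K)^d,
\]
with $C$ independent of $K$ and $M$. Fix $K$ with $CK^{-d}<\epsilon^2$.

Say that two points $g,g'$ of a configuration in $G$ \emph{conflict} if $Q_g\cap Q_{g'}\neq\emptyset$ and $\ell(g)/\ell(g')\in[1/M,M]$. This means that $g'g^{-1}$ lies in a certain compact identity neighbourhood. Let $u\in[0,1)$, $o\in O$ and $v_j\in[0,1)^d$, $j\in\Z$, be independent and uniform. Let $\Xi\subseteq G$ consist of the inverses of the maps
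\[
z\longmapsto(2M)^{u+j}\,o\bigl(z+(1+\epsilon/d)(m+v_j)\bigr)\qquad(j\in\Z,\ m\in\Z^d).
\]
The law of $\Xi$ is right-invariant, and $\Xi$ has no conflicts. It meets $E^{-1}$ if some cube $Q_g$, $g\in\Xi$, of side less than $M/K$ contains $\overline B$ in its interior. For the cubes with $j=0$, the probability of this tends to $(1+\epsilon/d)^{-d}>1-\epsilon$ as $M\to\infty$. Fix $M$ for which it exceeds $1-\epsilon$.

By Lemma~\ref{lem:simulation}, $\Xi$ is a limit in law of point processes on $G$ that are factors of $Y\defeq\Pi$. Meeting $E^{-1}$ is an open condition, and so is the absence of conflicts and multiple points in a given compact set. Take a good approximation and delete all points that are multiple or in conflict. The result has the form $\omega_y$ for a cross section $S$ of $Y$. It has no conflicts and meets $E^{-1}$ with probability greater than $1-\epsilon$. Any two points of $E^{-1}$ conflict, so $|\omega_y\cap E^{-1}|\leq1$, and hence $\iota\theta(E^{-1})\leq1$.

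We now compute $h(\gamma)$ for $X\times Y\to Y$. Within a finite set $F\subseteq[s]$, the points $t$ with $\tau<p_F(t)\leq M^d\tau$ correspond to disjoint cubes. So their variables $\gamma_t$ are independent, and
\[
\int_0^1H(\gamma_{F^\tau})\,d\tau\,\geq\,H(\gamma)\sum\nolimits_{t\in F}\bigl(p_F(t)-M^{-d}p_F(t)\bigr)\,=\,(1-M^{-d})H(\gamma).
\]
Thus $h_1(\gamma)-h(\gamma)\leq M^{-d}H(\gamma)<\epsilon^2$. Lemma~\ref{lem:correction} gives an independent process $\gamma'$ on an extension of $X\times Y$ with $\PP_S(\gamma\neq\gamma')<\epsilon$.

We use $Y$ and $\gamma'$ to predict $\alpha(x)$. If there is a point $g\in\omega_y\cap E^{-1}$, choose $i$ with $g_ig\in V^{-1}V$, and take the $i$-th coordinate of $\gamma'_{gy}$. The prediction can only fail if there is no such point, if $\gamma'_{gy}\neq\gamma(gx)$, or if $\alpha(g_igx)\neq\alpha(x)$. Each of these events has probability less than $\epsilon$. For the second this follows from \eqref{eq:errors}, and for the third from the independence of $x$ and $y$. Finally, the action generated by $Y$ and $\gamma'$ is a factor of $Y\times\Pi\cong\Pi$. The relatively independent joining over it yields an element of $\mathcal O(\alpha,3\epsilon)$.
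\end{proof}

\section{The weak Pinsker property}\label{sec:pinsker}

\subsection{Unimodular groups}
We use the following form of Austin's theorem \cite[Theorem A]{Aus18}. Let $X\to Y$ be a factor map of ergodic transformations and let $\epsilon>0$. Then there is an intermediate factor $W$, of relative entropy less than $\epsilon$ over $Y$, such that $X$ is isomorphic over $W$ to the product of $W$ and a Bernoulli shift.

\begin{theorem}\label{the:split}
Let $G$ be unimodular. If an ergodic action $X$ factors onto $\Pi$, then $X\cong X\times\Pi$.
\end{theorem}

\begin{proof}
There are factor maps $X\to Y\times\Pi\to Y$ with $Y=\Pi$. Let $S$ be a cocompact cross section of $Y$. The relation $R$ is ergodic and hyperfinite, and it preserves the non-atomic measure $\nu$. So it is generated by one aperiodic ergodic transformation \cite{CFW81}, which lifts to an ergodic transformation of $X_S$. By Subsection~\ref{sub:ext}, the systems $(Y\times\Pi)_S$ and $(X\times\Pi)_S$ are the products of $S$ and of $X_S$ with the Bernoulli shift $[0,1]^\Z$. In particular, $X_S$ has infinite relative entropy over $S$.

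Austin's theorem gives $X_S\cong W\times B$, where $W$ contains $S$ and $B$ is a Bernoulli shift, necessarily of infinite entropy. By Ornstein's theorem, $B\cong B\times[0,1]^\Z$. Hence $X_S\cong(X\times\Pi)_S$ over $S$, which means that $X\cong X\times\Pi$ over $Y$.
\end{proof}

\subsection{A rigid extension}
We next construct an extension of positive entropy in which different points of one fibre disagree in a fixed proportion of their symbols. It may be seen as a stationary relative of Schulman's tree codes \cite{Sch96}. For single transformations, positive entropy is incompatible with this kind of separation; compare \cite{OW04}.

\begin{proposition}\label{pro:rigid}
Let $G$ be non-unimodular, and let $Y$ be a free ergodic action with cocompact cross section $S$. There are an ergodic extension $X\to Y\times\Pi$ and a partition $\alpha$ of $X_S$ such that every self-joining $(x,x')$ of $X$ over $Y$ satisfies
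\[
\PP_S(\alpha(x)\neq\alpha(x'))\,\geq\,\tfrac12\,\PP_S(x\neq x').
\]
\end{proposition}

\begin{proof}
Let $A_0\defeq\{0,1\}$. For $n\geq1$, put $\epsilon_n\defeq2^{-n-1}$ and let $A_n$ be a set of size $2/\epsilon_n$. Choose Borel maps $\sigma_1=\mathrm{id},\sigma_2,\ldots$ with $[s]=\{\sigma_is\mid i\geq1\}$. The finite sets
\[
N_n(s)\,\defeq\,\{\sigma_is\mid i\leq n,\ w(\sigma_is,s)\geq1/n\}
\]
contain $s$ and increase to $[s]$. A \emph{configuration} on $[s]$ is a family $b=(b_n(t))_{n\geq0,\,t\in[s]}$ with $b_n(t)\in A_n$. We write
\[
\beta_n(s)\,\defeq\,(b_i(t))_{i\leq n,\ t\in N_n(s)} .
\]
The number of possible values of $\beta_n(s)$ has a bound $m_n$ that does not depend on $s$.

\emph{The codes.} For $n\geq1$, choose $\delta_n<1/(n+1)$ with $4m_{n+1}^2\delta_n<\epsilon_n^2$. Let $T_n$ be the map that Lemma~\ref{lem:typeIII}(ii) provides for $\delta_n$. Fix $s$. For each $t\in T_n^{-1}(s)$ and each possible value $u$ of $\beta_{n+1}(s)$, choose $c_n(t,u)\in A_n$ uniformly and independently. For $u\neq v$, the total weight of the points $t$ with $c_n(t,u)=c_n(t,v)$ has mean $\epsilon_n/2$, and its variance is at most $\sum_tw(t,s)^2\leq\delta_n$. By Chebyshev's inequality and a union bound, some choice satisfies
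\begin{equation}\label{eq:code}
\sum\nolimits_{t\in T_n^{-1}(s)}w(t,s)\,1\{c_n(t,u)\neq c_n(t,v)\}\,>\,1-\epsilon_n\qquad\text{for all }u\neq v .
\end{equation}
These strict inequalities are witnessed by finitely many $t$. So we need only select among countably many candidates, and $c_n$ can be taken to be Borel.

\emph{The extension.} Call a configuration \emph{valid} if
\begin{equation}\label{eq:valid}
b_n(t)\,=\,c_n\bigl(t,\beta_{n+1}(T_nt)\bigr)\qquad(n\geq1,\ t\in[s]).
\end{equation}
Since $\delta_n<1/(n+1)$, the right-hand side involves only symbols at points of strictly larger weight than $t$. Hence, for any given $b_0$, finitely many of these equations can be solved in order of decreasing weight. By compactness, every $b_0\in\{0,1\}^{[s]}$ extends to a valid configuration.

Consider the probability measures on valid configurations under which the $b_0(t)$ are independent fair bits. They form a non-empty compact convex set, which is a Borel function of $s$ and depends only on $[s]$. By amenability of $R$, we can select one of them in a measurable way that depends only on $[s]$. Explicitly, take a Borel selection, make it constant on $R_n$-classes by copying its value at the first point, and pass to a weak$^*$ limit point. This defines an extension of $Y$.

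With maps $\phi_i\colon S\to S$ as in Lemma~\ref{lem:typeIII}(i), the labels $(b_0(\phi_it))_{i\geq1}$, $t\in[s]$, are independent and uniform in $\{0,1\}^\N$. So our extension factors onto $Y\times\Pi$. The latter is ergodic, since $\Pi$ is mixing. Hence almost every ergodic component factors onto it too. Let $X$ be such a component. The points of $X_S$ are pairs $(s,b)$ with $b$ valid, and we put $\alpha(s,b)\defeq b_1(s)$.

\emph{Rigidity.} Consider a self-joining of $X$ over $Y$, with configurations $b$ and $b'$. By \eqref{eq:transport}, \eqref{eq:valid} and \eqref{eq:code},
\begin{align*}
\PP_S(b_n\neq b'_n)\,&=\,\int_S\sum\nolimits_{t\in T_n^{-1}(s)}w(t,s)\,\mu_s\bigl(b_n(t)\neq b'_n(t)\bigr)\,d\nu(s)\\
&\geq\,(1-\epsilon_n)\,\PP_S(\beta_{n+1}\neq\beta'_{n+1}).
\end{align*}
The word $\beta_{n+1}(s)$ contains $b_{n+1}(s)$, and $\prod_n(1-\epsilon_n)\geq1/2$. By induction we get
\[
\PP_S(b_1\neq b_1')\geq\tfrac12\,\PP_S(\beta_{n+1}\neq\beta'_{n+1})\qquad\text{for all }n\geq1 .
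\]
As $n\to\infty$, the events $\{\beta_n\neq\beta'_n\}$ increase to $\{b\neq b'\}$.
\end{proof}

\subsection{Non-unimodular groups}

\begin{theorem}\label{the:nosplit}
Let $G$ be non-unimodular and admissible. There is a free ergodic action $X$ that factors onto $\Pi$ and is not isomorphic to any product $W\times B$ in which $B$ is a non-trivial factor of $\Pi$.
\end{theorem}

\begin{proof}
Let $Y$ be a free ergodic action of zero entropy, and take $X$ and $\alpha$ from Proposition~\ref{pro:rigid}. Suppose that $X=W\times B$, where $B$ is non-trivial and $\psi\colon\Pi\to B$ is a factor map. By Proposition~\ref{pro:zero}(iii), $Y$ is $W$-measurable.

For $r\in\R$, let $\tau_r$ translate the second coordinate of $G\times\R$ by $r$. This defines a measure preserving flow on $\Pi$ that commutes with $G$, and $\tau_r$ is ergodic for $r\neq0$. For $(v,\eta)\in W\times\Pi$, the pair
\[
x\defeq(v,\psi(\eta)),\qquad x_r\defeq(v,\psi(\tau_r\eta))
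\]
is a self-joining of $X$ over $Y$. Let $r\neq0$. The event $\{\psi(\eta)=\psi(\tau_r\eta)\}$ is $G$-invariant, so it has probability $0$ or $1$. The second case is excluded, because $\tau_r$ is ergodic and $B$ is non-trivial. So $x\neq x_r$ almost surely, and Proposition~\ref{pro:rigid} gives
\[
\PP_S(\alpha(x)\neq\alpha(x_r))\geq1/2 .
\]

Let $U$ be a precompact identity neighbourhood as in Subsection~\ref{sub:cross}. Define a partition $\tilde\alpha$ of $X$ by $\tilde\alpha(ux)\defeq\alpha(x)$ for $u\in U$ and $x\in X_S$, and let it be constant elsewhere. By \eqref{eq:campbell},
\[
\PP(\tilde\alpha(x)\neq\tilde\alpha(x_r))\,=\,\iota\,\theta(U^{-1})\,\PP_S(\alpha(x)\neq\alpha(x_r))\,\geq\,\iota\,\theta(U^{-1})/2 .
\]
But the left-hand side tends to $0$ as $r\to0$, since a measure preserving flow acts continuously on the measure algebra. This contradiction proves the theorem.
\end{proof}

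\end{document}
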